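\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.7cm]{geometry}

\let\f=\frac
\let\p=\partial
\let\Lam=\Lambda
\def\e{\epsilon}
\def\ka{\kappa}
\def\h{{\rm h}}
\def\R{\mathbb R}
\def\PP{\mathbb P}
\def\tin{t_{\rm in}}
\def\sz{\mathsf z}
\def\sw{\mathsf w}
\def\sa{\mathsf a}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cL{{\mathcal L}}
\def\cN{{\mathcal N}}
\def\cT{{\mathcal T}}
\def\cV{{\mathcal V}}
\def\cW{{\mathcal W}}
\def\eqdef{\buildrel\hbox{\footnotesize def}\over =}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rmk}{Remark}[section]
\newtheorem{col}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Blow-up with viscosity in one direction]
{Finite time blow-up of small solutions to the $3$-D Navier-Stokes system
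with viscosity in only one direction}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The $3$-D incompressible Navier-Stokes system has global strong solutions for
small data when viscosity acts in at least two directions. Whether one direction
is enough in the whole space has been an open problem.

We give a negative answer in the Sobolev spaces of order $s\in(2,3)$, for which
strong solutions exist locally and are unique. For every positive vertical viscosity
we construct initial data, arbitrarily small in $H^s(\R^3)\cap C^{1,s-2}(\R^3)$,
whose solution has finite lifespan. There is no force and no boundary.
The singularity comes from a cascade of vorticity layers near the vertical axis,
in which the viscosity acts at leading order.
\end{abstract}

\maketitle

\noindent{\sl Keywords:} Navier-Stokes system, anisotropic, one-directional
dissipation, lifespan, blow-up

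\vskip0.2cm
\noindent{\sl AMS Subject Classification:} 35Q30, 35B44, 76D03

\section{Introduction}\label{Sect1}

This paper is concerned with the following $3$-D incompressible Navier-Stokes
system with only vertical viscosity:
\begin{equation}\label{NS}
\left\{\begin{array}{l}
\p_tu+u\cdot\nabla u-\nu_3\p_3^2u+\nabla P=0,\qquad(t,x)\in\R^+\times\R^3,\\
{\rm div}\,u=0,\\
u|_{t=0}=u_0.
\end{array}\right.
\end{equation}
It is the most degenerate viscous member of the family obtained by replacing
$\nu\Delta$ with $\nu_1\p_1^2+\nu_2\p_2^2+\nu_3\p_3^2$.

When at least two of the coefficients are positive, small data generate global
solutions \cite{FK,CDGG,Pa}. Arbitrary data do so as well, once a single
coefficient exceeds a threshold which depends only on their norms and on the other
coefficients; see \cite{PZ} and \cite[Corollaries 1.1 and 1.2]{HL}.
For \eqref{NS}, Hao and Liu \cite[Theorem 1.4]{HL} proved that any divergence-free
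$u_0\in H^{\sigma,0}=L^2(\R_{x_3};H^\sigma(\R^2))$ with $\sigma>2$ generates a unique local
solution in the class
\begin{equation}\label{class}
u\in L^\infty_T(H^{\sigma,0}),\qquad \p_3u\in L^2_T(H^{\sigma,0}),
\end{equation}
whose lifespan satisfies
$$T^\star\gtrsim\min\bigl\{\nu_3^{\f13}\|u_0\|_{H^{\sigma,0}}^{-\f43},\,
\nu_3^3\|u_0\|_{H^{\sigma,0}}^{-4}\bigr\}.$$
They left open whether $T^\star=\infty$ above a similar threshold for $\nu_3$.
After a rescaling of time, this is the question of global existence for small data.

Paicu and Zhang \cite{PZ} proved small-data global existence in the strip
$\R^2\times[0,1]$ with Dirichlet conditions, and raised the question for the whole
space. It is also stated as an open problem by Lin, Wu and Zhu \cite{LWZ}, who
obtained global solutions with the help of a background magnetic field. In two
dimensions, Paicu and Zhu \cite{PZhu} recently showed that vertical viscosity does
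stabilize small symmetric data.

Our main result shows that the answer in $\R^3$ is negative.

\begin{thm}\label{thm1}
{\sl Let $\nu_3>0$, $s\in(2,3)$ and $\varepsilon_0>0$. There exist a finite time $T$ and a
divergence-free vector field $u_0$ with
$$\|u_0\|_{H^s(\R^3)}+\|u_0\|_{C^{1,s-2}(\R^3)}\leq\varepsilon_0,$$
such that \eqref{NS} has no solution on $[0,T]$ in the class \eqref{class}, for any
$\sigma>2$. In particular, the unique strong solution has lifespan $T^\star\leq T<\infty$.}
\end{thm}

\begin{rmk}\begin{enumerate}
\item[(1)] Thus no condition of the form $\nu_3\geq F(\|u_0\|_{H^s})$, $s<3$, guarantees
global existence, and two viscous directions is the minimal number for a small-data
theory at this regularity. For $s>\f52$ the data also belong to the classical
well-posedness class of the Euler equations.
\item[(2)] Our datum depends on $\nu_3$, and it is smooth only away from the vertical axis.
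The method does not reach $s\geq3$, where the problem remains open.
\end{enumerate}\end{rmk}

The construction also rules out an a priori estimate for smooth solutions.

\begin{col}\label{col1}
{\sl With $\nu_3,s,\varepsilon_0,T$ as above, there are solutions $u^{(n)}\in C([0,T];H^\infty)$ of
\eqref{NS} such that $\|u^{(n)}(0)\|_{H^s}\leq\varepsilon_0$ and
$\int_0^T\|{\rm curl}\,u^{(n)}\|_{L^\infty}dt\to\infty$.}
\end{col}

Singularities of the unforced Euler equations were constructed from $C^{1,\alpha}$ data in
\cite{El,CMZ1}, and recently from smooth data in \cite{OE,ABC}. With an external force, blow-up has
been obtained for weak fractional dissipation \cite{CMZ2} and for the classical
Navier-Stokes system \cite{ONS}. None of these results applies to \eqref{NS}.

Let us describe the mechanism. Near the vertical axis, the horizontal part of a
reflection-symmetric flow is approximately a strain $(-Ax_1,Ax_2)$ with $A=A(x_3,t)$.
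For a weak vorticity $\omega$ placed there, $q=x_1\omega^1$ and $\zeta=-\omega^3$ satisfy, to leading order,
$$(\p_t+u\cdot\nabla-\p_3^2)q=-2Aq,\qquad(\p_t+u\cdot\nabla-\p_3^2)\zeta=q\,\p_3A.$$
Suppose that $\omega$ starts at distance about $e^{-\rho}$ from the axis, and that a negative $A$
stretches it by almost $e^\rho$. Then $q$ gains almost $e^{2\rho}$, so an initial velocity
slightly larger than $e^{-2\rho}$ produces a large $\zeta$. This is the origin of the condition $s<3$.
If $A$ now becomes positive, $\zeta$ is carried back to the axis and creates its own
strain. We shape it so that this strain repeats the cycle, faster and with a larger $\rho$.
The viscosity concentrates $q$ at the height where the stretching ends last. Hence
each new $\zeta$ comes from an almost point-like source in $x_3$ and has a Gaussian profile,
regardless of the earlier history. This allows the induction to close.

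Several ideas come from earlier work. The cascade of layers, each amplified by the preceding
ones, is due to C\'ordoba, Mart\'\i nez-Zoroa and Zheng \cite{CMZ1,CMZ2}. Vorticity
production through a cycle of deformation appears for the forced Boussinesq system in
\cite{CLM}. As in \cite{OE}, we pass through exact smooth solutions and conclude by
stability. Lemma \ref{lemBS} is a variant of the key lemma of Kiselev and \v Sver\'ak \cite{KS}
in the form given by Zlato\v s \cite{Zl}. Hyperbolic coordinates were used for a model
problem in \cite{KT}, and our energy estimates are conormal ones in the spirit of \cite{MR}.
\smallskip

{\bf Organization of the paper.} Section \ref{Sect2} contains the coordinates and the
basic lemmas. Section \ref{Sect3} states the induction and proves the energy estimates.
One step of the induction occupies Sections \ref{Sect4}--\ref{Sect6}: we define the new
data, reduce the dynamics to a scalar equation, and analyze that equation.
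Theorem \ref{thm1} and Corollary \ref{col1} are proved in Section \ref{Sect7}.
\smallskip

\noindent{\bf Notations:} The constants $C,c>0$ may depend on $s$, but never on the step of the
induction or on the large parameter $\rho_0$. We write $a\lesssim b$ for $a\leq Cb$, and $o(1)$ for
a quantity tending to $0$ as $\rho_0\to\infty$, uniformly in the step.
We set $a_\pm=\max\{\pm a,0\}$. A norm $\|\cdot\|$ without subscript is a supremum norm
in space, and $\PP$ is the Leray projector.

\section{Logarithmic Coordinates and Some Technical Lemmas}\label{Sect2}

Until Section \ref{Sect7} we take $\nu_3=1$. All solutions are in $H^\infty$ and
{\it symmetric}: $u^i$ is odd in $x_i$ and even in the other two variables.
Such solutions exist locally, and by the Beale-Kato-Majda argument they continue as long as
$\omega={\rm curl}\,u$ stays bounded. We work in $\{x_1,x_2>0\}$ and put
$$z=x_3,\quad p=-\tfrac12\log(x_1x_2),\quad y=\tfrac12\log(x_1/x_2),\quad
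m=p-|y|,\quad r=|x_\h|\sim e^{-m},$$
$$Z_i=x_i\p_i,\quad Z=(Z_1,Z_2),\quad V_i=u^i/x_i,\quad w=u^3,\quad
h_i=\omega^i/x_i,\quad\zeta=-\omega^3.$$
We call $p$ the {\it depth}, and denote by $f_*(p)$ the restriction of $f$ to the
{\it diagonal} $y=0$. With $\cL=\p_t+V\cdot Z+w\p_z-\p_z^2$, the vorticity equation and
the identity $\omega\cdot\nabla u^3=\omega\cdot\p_3u$ give
\begin{equation}\label{vort}
\cL\zeta=\zeta\p_zw-\sum_{i=1}^2x_i^2h_i\p_zV_i,\qquad
\cL h_i=h\cdot ZV_i-\zeta\p_zV_i.
\end{equation}

Given any continuous path $\sz(t)$, a {\it trajectory} is a solution of
$\dot x_\h=u^\h(x_\h,\sz(t),t)$, that is,
$$\dot p=-\tfrac12(V_1+V_2),\qquad\dot y=\tfrac12(V_1-V_2).$$
The Feynman-Kac formula represents solutions of linear equations with principal part $\cL$
as averages over backward trajectories, where $\sz$ is a Brownian motion with generator
$\p_z^2$ and drift $-w$. In particular the support of $\omega$ moves along trajectories.
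If $\int\|w\|^2dt\leq1$, an event of probability $\pi_0$ without the drift has probability
at least $c\pi_0^2$ with it, by Girsanov's theorem and the Cauchy-Schwarz inequality.

\begin{lem}\label{lemBS}
{\sl Let $f$ be smooth and compactly supported in the open quadrant, extended as an odd
function of $x_1$ and $x_2$. Let $v$ be the decaying divergence-free planar field with
$\p_2v^1-\p_1v^2=f$, and set
$$U_i=U_i[f]=\f{v^i}{x_i},\qquad
\cA=\cA[f](r)=\f4\pi\int_{\xi_1,\xi_2>0,\ |\xi|>r}\f{\xi_1\xi_2}{|\xi|^4}f(\xi)\,d\xi.$$
Then
\begin{gather}
|U_1+\cA|\lesssim(1+y_-)\|f\|,\qquad|U_2-\cA|\lesssim(1+y_+)\|f\|,\label{BS1}\\
|U_1+\cA|+|U_2-\cA|\lesssim|f_*(m)|+\|Zf\|,\label{BS2}\\
|ZU|\lesssim|f_*(m)|+\|Zf\|\min\bigl\{1+|y|,\log(2+\|Z^2f\|/\|Zf\|)\bigr\},\label{BS3}\\
|Z^2U|\lesssim(1+|y|)\bigl(\|f\|+\|Zf\|+\|Z^2f\|\bigr),\label{BS4}\\
|U|\lesssim r^{-1}|{\rm Supp}\,f|^{\f12}\bigl(\|f\|+\|Zf\|\bigr).\label{BS5}
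\end{gather}
If the depths of ${\rm Supp}\,f$ lie in an interval of length $\rho$, then
\begin{equation}\label{BS6}
\cA=\f2\pi\int_{-\infty}^mf_*\,dp+O(\|f\|+\rho\|Zf\|).
\end{equation}}
\end{lem}

\begin{proof}
With $x=x_\h$ and $\bar\xi=(\xi_1,-\xi_2)$, the Biot-Savart law reads
$$U_2=\f2\pi\int_{\xi_1,\xi_2>0}\Bigl(\f{\xi_2(\xi_1-x_1)}{|x-\xi|^2|x-\bar\xi|^2}
+\f{\xi_2(\xi_1+x_1)}{|x+\xi|^2|x+\bar\xi|^2}\Bigr)f(\xi)\,d\xi,$$
and $-U_1$ is obtained by exchanging the indices. For $|\xi|\geq2r$ the bracket is
$2\xi_1\xi_2|\xi|^{-4}+O(r|\xi|^{-3})$. For $|\xi|\leq2r$ both terms are
$O(r^{-1}|x-\xi|^{-1})$, except for the first one on the square
$\{|\xi_1-x_1|\leq x_1/2,\ \xi_2\leq x_1\}$ when $y\geq0$. Away from this exception the error is
$O(\|f\|)$. It is also $O(|f_*(m)|+\|Zf\|)$, because
$|f(\xi)-f_*(m)|\leq\|Zf\|\sum_i|m+\log\xi_i|$.
On the square the kernel is odd in $\xi_1-x_1$, and the $\xi_2$-integral of its modulus is
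$O((|\xi_1-x_1|+x_2)^{-1})$. Hence the square contributes at most
$$C\int_0^1\f{\min\{\|f\|,a\|Zf\|\}}{a+e^{-2y}}\,da.$$
This proves \eqref{BS1} and \eqref{BS2}. It also shows that $1+y_\pm$ in \eqref{BS1} may be
replaced by $\log(2+\|Zf\|/\|f\|)$.

Let $Z_0=Z_1+Z_2$. By scaling, $Z_0U[f]=U[Z_0f]$. Moreover $\cA[Z_0f]$ is an angular
average of $f$ on the circle of radius $r$, so it is $O(|f_*(m)|+\|Zf\|)$. The divergence and
curl equations give, with $\Sigma=(Z_0+1)(U_1+U_2)$,
$$r^2Z_2U_1=x_2^2\Sigma+x_1x_2f,\qquad r^2Z_1U_2=x_1^2\Sigma-x_1x_2f.$$
These facts yield \eqref{BS3}. Differentiating the last identities and applying \eqref{BS3} to
$f$ and $Z_0f$ yields \eqref{BS4}. For \eqref{BS5} we may assume $y\geq0$. We then combine
$|v|\lesssim|{\rm Supp}\,f|^{\f12}\|f\|$ with the following form of ${\rm div}\,v=0$:
$$U_2=U_1-\f1{x_2}\int_0^{x_2}U_1[2f+Z_0f]\,dx_2'.$$
Finally, the measure defining $\cA$ is $\f2\pi\cosh^{-2}(2y)\,dp\,dy$, which gives \eqref{BS6}.
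\end{proof}

We also recall the interior estimate for the heat equation, see \cite{LSU}.

\begin{lem}\label{lemheat}
{\sl Let $0<\upsilon<1$. If $|f|+|(\p_t-\p_z^2)f|\leq1$ on a fixed cylinder, then $f$ is bounded
in $C^{1,\upsilon}$ with respect to $z$ and in $C^{1/2}$ with respect to $t$, away from the
parabolic boundary. This holds up to the initial time if the initial value is bounded in $C^2$,
and a bounded drift may be added to the operator.}
\end{lem}

By rescaling, the bounds $|f|\leq a$ and $|(\p_t-\p_z^2)f|\leq a'$, with $a\leq a'$, imply
$|\p_zf|\lesssim\sqrt{aa'}$.

For $0<\lambda\leq1$, let $Z^\alpha=Z_1^{\alpha_1}Z_2^{\alpha_2}(\lambda\p_z)^{\alpha_3}$ and
$\|f\|_k^2=\sum_{|\alpha|\leq k}\|Z^\alpha f\|_{L^2(dx)}^2$.

\begin{lem}\label{lemell}
{\sl For symmetric divergence-free fields we have, uniformly in $\lambda$,
$$\|w\|_k\leq C_k\|x_1x_2h\|_k,\qquad
\|V\|_k+\|\nabla_\h u^\h\|_k\leq C_k\bigl(\|\zeta\|_k+\|\p_zw\|_k\bigr).$$}
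\end{lem}

\begin{proof}
Smooth homogeneous Fourier multipliers of degree zero, in two or three variables, are bounded
for $\|\cdot\|_k$, since their commutators with $Z_i$ are of the same type.
Write $\omega^1=\p_2g^1$ with $g^1=-\int_{|x_2|}^\infty\omega^1dx_2'$, and similarly
$\omega^2=\p_1g^2$. Then $w=\Delta^{-1}(\p_2^2g^1-\p_1^2g^2)$. Also $\nabla_\h u^\h$ is obtained
from $\zeta$ and $\p_zw$ by planar multipliers. The maps $x_1x_2h_i\mapsto g^i$ and
$\p_iu^i\mapsto V_i$ commute with $Z^\alpha$, and they are bounded on $L^2$ by Hardy's inequality.
\end{proof}

\section{The induction scheme and the energy estimates}\label{Sect3}

\subsection{Statement of the induction}
Fix $\ka\in(0,\f1{10})$ such that $s(1+\ka)<3-2\ka$. To a large number $\rho$ we associate
\begin{gather*}
L=\log\rho,\quad Q=\log L,\quad E=e^{\sqrt L},\quad R=\rho^{1/1000},\quad
d=\rho/Q,\quad b=(1-\ka)\rho,\\
\e=L^{-30},\quad\theta=L^2\e,\quad D=L^{-3}\e,\quad\delta=L^5\theta^2.
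\end{gather*}
A subscript $n$ means $\rho=\rho_n$. Starting from a large $\rho_0$ and from $t_0=0$, $\tau_0=1$, we shall
define depths $\rho_n$, increasing times $t_n$ and time scales $\tau_n$ such that
\begin{equation}\label{growth}
Q_n\leq\f{\rho_{n+1}}{\rho_n}\leq2Q_n,\qquad D_n\leq\f{\tau_{n+1}}{\tau_n}\leq2D_n,\qquad
T_{n+1}\leq T_n\eqdef t_n+(1+Q_n^{-2})\tau_n.
\end{equation}
Consequently $n\leq L_n$, $\tau_n^{-1}\leq e^{L_n^2}$ and $\rho_{n-1}=o(\rho_n)$.
All solutions start at $\tin=1-\theta_0$. We put $\tau(t)=\tau_j$ for $t_j\leq t<t_{j+1}$.

Passing to the {\it $n$-th units} means replacing $(t,z)$ by $((t-t_n)/\tau_n,z/\sqrt{\tau_n})$,
multiplying $\zeta$, $V$ and strains by $\tau_n$, and multiplying $w,h$ by $\sqrt{\tau_n}$.
The variables $x_\h$ are unchanged. This preserves \eqref{vort}, except that its last term
acquires the factor $\tau_n^{-1}$.

We shall construct solutions $u^{(n)}$ on $[\tin,T_{n+1}]$, with $u^{(-1)}=0$. Their values on the axis are
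$$A_n(z,t)=-\p_1u^{(n),1}(0,0,z,t),\qquad\sw_n(z,t)=u^{(n),3}(0,0,z,t).$$
The initial vorticity of $u^{(n)}$ is a sum of {\it generations} $j=0,\dots,n$, defined in
\eqref{data} and \eqref{data0} below. Generation $j$ is initially supported in
$\{|p-\rho_j|\leq30d_j,\ |y-y_j|\leq7d_j\}$, where $y_0=0$ and $y_j=\ka\rho_j$ for $j\geq1$. It will stay in the box
$$\cB_j=\bigl\{|p-\rho_j|\leq100d_j,\ |y|\leq(1-\ka/2)\rho_j,\ z\in\R\bigr\},$$
on which $e^{-2\rho_j}\leq x_i\leq e^{-\ka\rho_j/3}$.

Let $\vartheta\in[0,1]$ be a fixed smooth even function of $y/d_j$, equal to $0$ for
$|y|\leq300d_j$ and to $1$ for $|y|\geq400d_j$. On $\cB_j$ we define
$$\chi(y)=\vartheta y_++400d_j(1-\vartheta),\quad\phi_1=x_1x_2e^{2\chi(y)},\quad
\phi_2=x_1x_2e^{2\chi(-y)},\quad\eta_i=\phi_ih_i.$$
Note that $\max\{x_i^2,x_1x_2\}\leq\phi_i\leq e^{-\ka\rho_j/2}$ and $\phi_1/\phi_2=e^{2\vartheta y}$.
Let $\Gamma=e^{800d_j}$ for $|y|\leq500d_j$, and $\Gamma=1$ otherwise.
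The induction carries four properties.
\smallskip

\noindent{\bf (A)$_n$ Bounds on the boxes.} For $j\leq n$, with $\rho=\rho_j$,
$\tau=\max\{\tau(t),\tau_j\}$ and $C_*=2-2^{j-n}$, the solution $u^{(n)}$ satisfies on $\cB_j$
\begin{equation}\label{A}
\begin{gathered}
\tau\bigl(|\zeta|+|Z\zeta|+|ZV|+|V_1+V_2|+{\bf1}_{|y|\geq300d_j}|V_1+A_{j-1}|\bigr)\leq C_*\rho^{\f13},\\
\tau^{\f12}\bigl(|\Gamma\eta|+|Z\eta|+|Zw|\bigr)\leq C_*\rho^{\f1{10}},\qquad
\tau^{\f32}|\p_z\zeta|+\tau|\p_z\eta|\leq C_*\rho^{\f23},\\
\tau^{\f32}x_i^2\phi_i^{-1}|\p_zV_i|\leq C_*\rho^{1.1},\qquad\tau^{\f32}|\p_zV|\leq C_*\rho^2.
\end{gathered}
\end{equation}

In the next three properties we use the $n$-th units and $\rho=\rho_n$.
\smallskip

\noindent{\bf (B)$_n$ The increment of the strain.} The function $a_n=A_n-A_{n-1}$ satisfies
$$\|a_n(t)\|_{C^{1,1/2}}\leq\rho R,\quad|a_n(z,t)-a_n(z,t')|\leq\rho R|t-t'|^{\f12}+1,\quad
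\int\|a_n\|\,dt\leq3\rho_{n+1}.$$
We have $|a_n|\leq1$ if $|z|\geq R$ or $t\leq0$, and $\|a_n\|_{C^1}\leq e^{-\sqrt\rho}$ before the time $t_{n-1}$.
At all times, $\|\sw_n-\sw_{n-1}\|_{C^2}\leq e^{-\sqrt\rho}$.
\smallskip

\noindent{\bf (C)$_n$ The turning point ($n\geq1$).} The strain $B=A_{n-1}$ satisfies
$$\int_{t<0}\sup_z(-B)\,dt=\Phi\eqdef(1-2\ka)\rho.$$
There are $\gamma\in[\rho/R,\rho]$ and a smooth function $\beta$, even in $z$, with $\beta(0,0)=0$, such that on
$\cN=\{|z|\leq10/R,\ |t|\leq R^{-2}\}$,
$$\p_t\beta,\ \p_z^2\beta\in[\gamma,2\gamma],\qquad|B-\beta|\leq R,\qquad|\p_z(B-\beta)|\leq\rho^{\f23}R.$$
At all points outside $\cN$ with $t\geq-R^{-2}$ we have $B\geq-\rho^{-4}$.
\smallskip

\noindent{\bf (D)$_n$ The return ($n\geq1$).} We have $\int_0^1B(0,t)\,dt=b$ and
$\int_{t<0}\sup_zB\,dt\leq6d$. For $t\geq0$ we have $B\leq b+d$, and
\begin{equation}\label{tube}
\int_{t>0}\ \sup_{z^2\leq L^2(t+\e^3)}|B(z,t)-B(0,t)|\,dt\leq\e\rho.
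\end{equation}
There is a smooth function $\bar B$, even in $z$, such that for $t\geq\f12$ and $|z|\leq L$,
\begin{equation}\label{Bbar}
|B-\bar B|\leq R,\qquad|\bar B-b|\leq d,\qquad|\p_t\bar B|+|\p_z^2\bar B|\leq\e\rho.
\end{equation}

\begin{prop}\label{main}
{\sl If $\rho_0$ is large enough, there are parameters satisfying \eqref{growth} and solutions $u^{(n)}$
with the data \eqref{data}, \eqref{data0}, for which {\rm(A)$_n$, (B)$_n$, (C)$_{n+1}$, (D)$_{n+1}$} hold
for all $n\geq0$. For each $j$, the vorticities $\zeta^{(n)}$ converge uniformly on
$\cB_j\times[t_j,t_{j+1}]$ (from $\tin$ on if $j=0$), and the limit has norm at least $1$ in
$L^1([t_j,t_{j+1}];L^\infty(\cB_j))$.}
\end{prop}

From now on until the end of Section \ref{Sect6}, we fix $n\geq0$, assume that the preceding steps have been
carried out, and write $\rho=\rho_n$, $A=A_{n-1}$, $\sw=\sw_{n-1}$.
Summing (B)$_j$ over $j<n$ gives $\int\|A\|\,dt\leq4\rho$. It also gives, in the $j$-th units, on
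$[t_j,t_{j+1}]$ for $j<n$ and on $[t_n,T_n]$ for $j=n$,
\begin{equation}\label{past}
|A|\leq R_j^4\Bigl(\f{\rho_j}{1+z^2}+1\Bigr),\quad|\p_zA|\leq\rho_jR_j^2,\quad
|A(z,t)-A(z,t')|\leq R_j^2\bigl(\rho_j|t-t'|^{\f12}+1\bigr).
\end{equation}
In the original units $\|\sw\|_{C^2}\leq e^{-\sqrt{\rho_0}/2}$. Since $\sqrt{2D_j}\leq(2Q_j)^{-100}$, this gives
$\|\sw\|_{C^2}\leq\rho^{-100}$ in the $n$-th units. Note also that $\sup_z(\pm A)\geq0$, as $A$ vanishes at infinity.

\subsection{Energy estimates}
In this subsection $u$ is the solution with generations $0,\dots,n$, on an interval
$[\tin,T']$ with $T'\leq T_n$. We assume that \eqref{A} holds with $C_*=2$ on all boxes.
Besides the location of the data, we only use that their norms $\|\zeta\|_k+\|\eta\|_k$ are at most
$C_ke^{\rho}$, which will be clear from \eqref{data} and \eqref{data0}.

By the first line of \eqref{A}, the depth changes by $o(d_j)$ along any trajectory in $\cB_j$.
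For $|y|\geq300d_j$ we have $\dot y=-A_{j-1}$, up to an error whose integral is $o(d_j)$.
So (C)$_j$ and (D)$_j$ show that generation $j$ remains in
\begin{equation}\label{supp}
|p-\rho_j|\leq31d_j,\qquad-(1-2\ka)\rho_j-Cd_j\leq y\leq(1-\ka)\rho_j+Cd_j,
\end{equation}
well inside $\cB_j$. Generation $0$ remains in $|y|\leq301d_0$.

\begin{prop}\label{energy}
{\sl {\rm(i)} There is $C$, independent of $k$, such that $\|\zeta\|_k+\|\eta\|_k\leq e^{C\rho}$ with $\lambda=1$,
provided $\rho_0$ is large in terms of $k$.

{\rm(ii)} Let $v$ be the velocity induced by the vorticity in $\cB_n$. Suppose that $v^1/x_1,v^2/x_2,v^3$ and their
first derivatives in $(p,y,z)$ are $O(e^{-c\rho})$ on $\cB_0,\dots,\cB_{n-1}$. Then on these boxes
$(\zeta,\eta)-(\zeta^{(n-1)},\eta^{(n-1)})$ is $O(e^{-c\rho/2})$ in $L^2(dx)$.}
\end{prop}

\begin{proof}
{\bf Step 1. The weighted system.} By \eqref{vort},
\begin{equation}\label{weighted}
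\cL\zeta=\zeta\p_zw-\sum_i\f{x_i^2}{\phi_i}\eta_i\p_zV_i,\qquad
\cL\eta_i=\bigl((M^0+M^1)\eta\bigr)_i-\phi_i\zeta\p_zV_i,
\end{equation}
where
$$M^0=(V_1-V_2)\,{\rm diag}\bigl(\chi'(y),-\chi'(-y)\bigr),\qquad
M^1=(V_1+V_2){\rm Id}+\Bigl(\f{\phi_i}{\phi_l}Z_lV_i\Bigr)_{i,l}.$$
Let $\tau=\max\{\tau(t),\tau_n\}$. The function $\chi'$ is bounded and vanishes for $|y|\leq300d_j$, and $|\chi''|\lesssim1/d_j$.
Thus on $\cB_j$,
$$|M^0|\lesssim|A_{j-1}|+\rho^{\f13}/\tau,\qquad|ZM^0|+|M^1|+|\p_zw|\lesssim\rho^{\f13}/\tau.$$
For the off-diagonal entries of $M^1$ we used $e^{2y}Z_2V_1-e^{-2y}Z_1V_2=\zeta$, and for $\p_zw$ incompressibility.
Moreover $M^0$ and $M^1$ are linear combinations of $V$ and $\nabla_\h u^\h$, with coefficients whose
derivatives of all orders are $O(\Gamma)$.

{\bf Step 2. Proof of (i).} Take $\lambda=e^{-\sqrt\rho}$, so that the bounds on $Z$-derivatives in \eqref{A} also
hold for $\lambda\p_z$. Put $\Lam=\rho^{\f14}\tau^{-\f12}$ and
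$$\cE=\|\zeta\|_k^2+\Lam^2\|\eta\|_k^2,\quad\cD=\|\p_z\zeta\|_k^2+\Lam^2\|\p_z\eta\|_k^2,\quad
X=\cE^{\f12}+\Lam^{-1}\cD^{\f12}.$$
In this step the implicit constants depend on $k$. Lemma \ref{lemell} gives
\begin{equation}\label{ell}
\|w\|_k\lesssim\Lam^{-1}\cE^{\f12},\qquad\|V\|_k+\|\nabla_\h u^\h\|_k+\|\p_zw\|_k\lesssim X.
\end{equation}
We use the Moser inequalities
\begin{gather*}
\|fg\|_k\lesssim\|f\|\|g\|_k+\|g\|\|f\|_k,\\
\|Z^{\alpha'}fZ^{\alpha''}g\|_0\lesssim\|f\|\|g\|_k+\|(Z,\lambda\p_z)g\|\|f\|_{k-1}
\qquad(\alpha''\neq0,\ |\alpha'+\alpha''|\leq k).
\end{gather*}
They are applied on the unit cubes in $(p,y,z/\lambda)$ which meet the support, and then summed. This is legitimate because the
density of $dx$ is comparable to a constant on each cube.

Let $|\alpha|\leq k$. We omit the powers of $\tau$, which are dictated by homogeneity. Then \eqref{A} and \eqref{ell} give the following
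bounds in $L^2$:
$$\begin{array}{l|l}
[Z^\alpha,V\cdot Z]\zeta,\quad Z^\alpha(\zeta\p_zw)&\rho^{1/3}X\\[2pt]
\Lam[Z^\alpha,V\cdot Z]\eta,\quad\Lam[Z^\alpha,M^0]\eta,\quad\Lam Z^\alpha(M^1\eta)&
\rho^{1/3}\cE^{1/2}+\Lam\rho^{1/10}X\\[2pt]
[Z^\alpha,w\p_z]\zeta,\quad\Lam[Z^\alpha,w\p_z]\eta&\rho^{2/3}\cE^{1/2}+\rho^{1/10}\cD^{1/2}.
\end{array}$$
The two remaining terms have the form $Z^\alpha(f\p_zV_i)$. When $\alpha''\neq0$ we write
$$Z^{\alpha'}f\,\p_zZ^{\alpha''}V_i=\p_z(Z^{\alpha'}fZ^{\alpha''}V_i)-Z^{\alpha'}\p_zf\,Z^{\alpha''}V_i.$$
For $f=x_i^2\phi_i^{-1}\eta_i$ we have
\begin{gather*}
\|Z^\alpha f\,\p_zV_i\|_0\lesssim\rho^{1.1}\Lam^{-1}\cE^{\f12},\qquad
\|Z^{\alpha'}\p_zf\,Z^{\alpha''}V_i\|_0\lesssim\rho^{\f23}X,\\
\|Z^{\alpha'}fZ^{\alpha''}V_i\|_0\lesssim\rho^{\f1{10}}X.
\end{gather*}
For $f=\Lam\phi_i\zeta$ these three norms are $o(1)\Lam X$ in the original units. Indeed, on $\cB_j$ the product of
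$\phi_i$ with any quantity in \eqref{A} is $O(e^{-c\rho_j})$.

Thus $\cL Z^\alpha\zeta$ and $\Lam(\cL-M^0)Z^\alpha\eta$ are of the form $F+\p_zF'$, where, with $\tau$ restored,
$$\|F\|_0\lesssim\rho^{0.85}\tau^{-1}\cE^{\f12}+\rho^{\f5{12}}\tau^{-\f12}\cD^{\f12},\qquad
\|F'\|_0\lesssim\Lam\cE^{\f12}+o(1)\cD^{\f12}.$$
Since ${\rm div}\,u=0$, the energy estimate gives, wherever $\tau$ is constant,
$$\f{d}{dt}\cE\leq\bigl(2\|M^0\|+C_k\rho^{0.85}\tau^{-1}\bigr)\cE.$$
We have $\int\|M^0\|dt\leq C\rho$ and $\int\tau^{-1}dt\leq2(n+1)$. The jumps of $\Lam$ cost a total factor
$\tau_n^{-1}$, and returning to $\lambda=1$ costs $e^{k\sqrt\rho}$. This proves (i).

{\bf Step 3. Proof of (ii).} Subtract the systems \eqref{weighted} for $u$ and $u^{(n-1)}$ on the old boxes.
Define $\cE,\cD$ for the difference, with $k=0$. The field $u-v-u^{(n-1)}$ is induced by the difference of
the old vorticities, so it satisfies \eqref{ell}. Each term of the equation is a product of a
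difference and a quantity bounded by \eqref{A}. It is estimated as the term in Step 2 in which all derivatives
fall on that factor. The terms containing $v$ are $O(e^{-c\rho+o(\rho)})$ in $L^2$, by (i) for $u^{(n-1)}$.
On the old boxes $\int\|M^0\|dt=o(\rho)$, so the Gronwall factor is $e^{o(\rho)}$.
\end{proof}

\section{Construction of the new generation}\label{Sect4}

In Sections \ref{Sect4}--\ref{Sect6} we use the $n$-th units unless stated otherwise.

\subsection{Concentration at the turning point}
Let $n\geq1$, so that $B=A$. In the original units, fix an odd function $\psi_0\in C_c^\infty(\R)$ with
$0\leq\psi_0\leq1$ on $\R^+$ and $\psi_0=1$ on $[\f12,2]$. Let $\psi$ solve
$$\p_t\psi+\sw\p_z\psi-\p_z^2\psi=-2B\psi,\qquad\psi|_{\tin}=\psi_0.$$
It is odd in $z$. For $z>0$, it is the average of $\psi_0\exp(-2\int B)$ over backward paths killed at $0$,
and so it is positive. Let $\Psi$ be the supremum of $|\psi|$ up to the time $T_n$, and set
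$$\ell=\gamma^{-\f14},\qquad\cW=\{|z|\leq L^2\ell,\ |t|\leq L^2\ell^2\},\qquad J=\iint_\cW\psi\,\p_zB\,dz\,dt.$$

\begin{lem}\label{lemturn}
{\sl We have $e^{2\Phi-\rho^{0.97}}\leq\Psi\leq2e^{2\Phi}$, and $|\psi|\leq\rho^{-20}\Psi$ outside $\cW$. Moreover
$$L^{-C}\Psi\leq J\leq L^C\Psi,\qquad\iint_\cW(\psi\p_zB)_-\,dz\,dt\leq\rho^{-\f1{15}}J.$$}
\end{lem}

\begin{proof}
{\bf Step 1. The size of $\Psi$.} The upper bound follows from (C)$_n$. For the lower bound we exhibit a tube of
almost optimal paths. Consider the interval $[t_j,t_{j+1}]$, $j<n$, in the $j$-th units, and divide it into pieces
of length about $\rho_j^{-0.1}$. On each piece choose a point of $[2\rho_j^{-0.05},\rho_j^{0.03}]$ at which $-B$ is maximal
at the start of the piece. Join these values by linear transitions of duration $\rho_j^{-0.2}$, beginning
at $1$ and ending at $\sqrt{\tau_{j+1}/\tau_j}$. By \eqref{past} and the evenness of $B$, every path within
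distance $\rho_j^{-0.05}$ of this curve is positive and satisfies
$$\int(-B)\,dt\geq\int\sup_z(-B)\,dt-\rho_j^{0.96}.$$
The curve has Dirichlet energy $O(\rho_j^{0.36})$. The Cameron-Martin formula and the small-ball estimate for
Brownian motion show that the union of these tubes is followed with probability at least
$\exp(-\sum_{j<n}\rho_j^{1/2})$. The drift at most squares this bound, up to a constant. This gives the lower bound.

Since $\int_{-R^{-2}}^0\sup_z(-B)\,dt\geq\f12\gamma R^{-4}-1$ and $\gamma R^{-4}\geq\rho^{0.995}$, we deduce that
$|\psi|\leq\rho^{-30}\Psi$ for $t\leq-R^{-2}$.

{\bf Step 2. Localization.} In this step we measure $z$ in units of $\ell$ and $t$ in units of $\ell^2$.
In $\cN$ the potential $\cV=2\ell^2B$ satisfies
$$4t+z^2-1\leq\cV\leq2t+2z^2+1\quad(t\leq0),\qquad\cV\geq2t+z^2-1\quad(t\geq0).$$
We claim that $|\psi|\leq\rho^{-30}\Psi$ on $\cN_1=\cN\cap\{t\leq-L,\ z^2\leq5|t|\}$. Suppose that this fails at
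$(z,t)$ with $z>0$. Lemma \ref{lemheat} gives $|\p_z\psi|\leq\rho^2\Psi$. Hence $\psi(\cdot,t)\geq\f12\rho^{-30}\Psi$ on an
interval whose length and distance to $0$ are at least $\rho^{-33}$. One time unit later,
$\psi\geq\rho^{-C}e^{-C|t|}\Psi$ on $[1,2]$. Following paths which stay in $[\f12,3]$ until time $0$, we obtain
$\Psi\geq\rho^{-C}e^{t^2-C|t|}\Psi$. This is impossible for $|t|\geq L$.

Now take a point outside $\cW$ which is not covered by Step 1. Stop the backward path when it reaches $\cN_1$,
the initial time of $\cN$, or the core $\{|z|\leq L,\ |t|\leq L\}$. Before that moment $B\geq-\rho^{-4}$, and $\cV\geq1$ inside $\cW$.
The first two alternatives contribute at most $2\rho^{-30}\Psi$. A path which reaches the core must
either spend a time $L^2/2$ in $\cW$, or travel a distance $L^2/2$ within a time $L^2$.
These paths contribute at most $e^{-cL^2}\Psi$.

{\bf Step 3. The source.} In the units of Step 2 the potential is $O(L^4)$ near $\cW$. By Lemma \ref{lemheat},
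$\psi\geq\Psi/2$ on a cylinder of size $L^{-C}$ at distance at least $L^{-C}$ from $z=0$, and this cylinder lies in $\cW$.
Since $\psi\p_z\beta\geq0$, $|\p_z\beta|\sim\gamma|z|$ and $\gamma\ell^4=1$, we get
$L^{-C}\Psi\leq\iint_\cW\psi\p_z\beta\leq L^C\Psi$. On the other hand,
$$\iint_\cW|\psi\,\p_z(B-\beta)|\lesssim\Psi\rho^{\f23}RL^4\ell^3\leq\rho^{-\f1{12}}R^2\Psi.\qedhere$$
\end{proof}

We set
$$\sa=\sqrt{4\pi}/J=e^{-2\Phi+o(\rho)},\qquad S=\sa\,\psi\,\p_zB\,{\bf1}_\cW,\qquad
G(z,t)=t^{-\f12}e^{-z^2/4t}.$$
For $n=0$ there is no turning point. In that case we define $S$ to be $\sqrt{4\pi}$ times the Dirac mass at $(0,0)$, and
$\bar B=b\,G(\e z,1+\e^2t)$. We put $B=\bar B$ for $t\geq\tin$, and $B=\bar B(0,t)$ for $t<\tin$.
Then \eqref{tube} and \eqref{Bbar} hold. The strain $\bar B$ will be produced by an additional layer in the data.

Let $\sz$ be the backward Brownian motion, without drift, starting from $\sz(t)=z$. Define a signed measure on pairs
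consisting of a birth time $t^\circ$ and a path by
$$\int\Upsilon\,d\mu_{z,t}=\mathbb E\int_{t^\circ<t}S(\sz(t^\circ),t^\circ)\,\Upsilon(t^\circ,\sz)\,dt^\circ.$$
Conditionally on the birth point, $\sz$ is a Brownian bridge. For $t\geq\f14$ the total mass $\cG(z,t)$ is an even
solution of the heat equation, and $\cG-G=O(\rho^{-1/5})$ in $C^2$. By Lemma \ref{lemturn}, the negative part of $\mu_{z,t}$ has mass
$O(\rho^{-1/15})$. For $|z|\geq L/8$ the total variation is at most $e^{-cL^2}$, at all times.

For $t\geq\f34$ and $|z|\leq L/8$, call a path {\it good} if
$$|\sz(t')|\leq\tfrac L2(t'_++\e^3)^{\f12}\ \text{ on }[t^\circ,t],\qquad
|\sz(t')-z|\leq L^2\sqrt\theta\ \text{ on }[t-L^2\theta,t].$$
By the Gaussian tail bounds for the bridge, the other paths have total variation at most $e^{-cL^2}$.
On good paths \eqref{tube} gives
\begin{equation}\label{Y}
\Bigl|\int_{t^\circ}^tB(\sz(t'),t')\,dt'-b-Y(t)\Bigr|\leq2\e\rho,\qquad Y(t)\eqdef\int_0^tB(0,t')\,dt'-b.
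\end{equation}
Here $Y(1)=O(\e^2\rho)$, and $Y'=(1+o(1))b$ for $t\geq\f12$.

\subsection{The four layers}
The new generation consists of four layers of increasing depth. Layer 4 is negative, and stretches the next
generation. Layer 3 is a short positive pulse which pushes layer 4 across the diagonal. Layer 1 arrives later and
almost cancels layer 4, so that a turning point occurs. It also pulls in layer 2, which then brings the next generation back.

Let $H$ be a fixed smooth increasing function of $y/(\e\rho)$, with $H=0$ for $y\leq0$ and $H=1$ for $y\geq\e\rho$.
Put $K=d/\theta$, $\bar t=1+Q^2\theta$, and
\begin{gather*}
K_1=K,\quad K_2=Q\rho/D,\quad K_3=3K,\\
H_1=H(y-Y(\bar t)),\quad H_2=H_4=H(y-d/2),\quad H_3=H(y)-H(y-Y(1+10\theta)).
\end{gather*}
The first three layers will follow a triangular linear model. Set $B_1=B$, and for $l=1,2,3$,
\begin{equation}\label{model}
f_l(y,z,t)=\int H_l\Bigl(y-b+\int_{t^\circ}^tB_l(\sz(t'),t')\,dt'\Bigr)d\mu_{z,t},\qquad
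B_{l+1}=B_l+K_lg_l{\bf1}_{t\geq1-\theta},
\end{equation}
where $g_l=f_l|_{y=0}$. For $|z|\leq L/8$, we say that layer $l$ is {\it off} (resp.\ {\it on}) at $(z,t)$ if, for every
good path, $H_l$ equals $0$ (resp.\ $1$) within distance $\e\rho$ of its argument in \eqref{model} at $y=0$.
Then $g_l$ equals $0$ (resp.\ $\cG$) up to $O(e^{-cL^2})$.

\begin{lem}\label{lemmodel}
{\sl Let $t\geq1-\theta$ and $|z|\leq L/8$.

{\rm(i)} Layer 1 is off for $t\leq\bar t-C\e$, and on for $t\geq\bar t+C\e$.

{\rm(ii)} There is $t_*=\bar t+(\f12+o(1))\theta$ such that layer 2 is off for $t\leq t_*+\delta/2$. In the region
$$\cT=\{t_*\leq t\leq t_*+3D,\ z^2\leq3L^2(t-t_*+\e^3)\},$$
it is on for $t\geq t_*+2\delta$, and $|g_2(z,t)-g_2(0,t)|\lesssim L^3\delta/\e$ for $t\leq t_*+2\delta$.

{\rm(iii)} Layer 3 is on for $1+\theta\leq t\leq1+9\theta$, and off for $t\geq1+11\theta$.}
\end{lem}

\begin{proof}
Part (i) follows from \eqref{Y}. For $t\geq\f12$, the function $f_l$ is bounded and even in $z$, and it satisfies
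$$\p_tf_l-B_l\p_yf_l=\p_z^2f_l,\qquad|\p_yf_l|\lesssim(\e\rho)^{-1}.$$
After the translation of $y$ by $\int B_l(0,t)\,dt$, its heat operator is
$O(|B_l(z,t)-B_l(0,t)|/\e\rho)$. For $l=1$ this is $O(1)$ on $|z|\leq2$, by \eqref{Bbar}.
Lemma \ref{lemheat} with $\upsilon=\f{44}{45}$ and the evenness give
\begin{equation}\label{g1}
|g_1(z,t)-g_1(0,t)|\lesssim\min\{|z|^{1+\upsilon},1\}\leq L\bigl(\min\{z^2,1\}+\e^3\bigr).
\end{equation}
Hence $|B_2(z,t)-B_2(0,t)|\leq\rho$ for $|z|\leq2\sqrt\e$. The same argument on cylinders of duration $\e$ now gives
$|g_2(z,t)-g_2(0,t)|\lesssim L(z^2/\e+\e^3)$ for $z^2\leq\e$. This implies the last assertion of (ii).

Let $\Xi$ be the argument of $H_2$ in \eqref{model} at $y=0$, and
$\Xi_0(t)=Y(t)+K\int_{1-\theta}^tg_1(0,t')\,dt'$. For $t\leq\bar t+\theta/4$ we have $\Xi\leq d/3$ on good paths.
On $[\bar t+\theta/4,\bar t+\theta]$ we have $\Xi_0=K(t-\bar t)+o(d)$ and $\Xi_0'=(1+o(1))K$.
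We define $t_*$ by $\Xi_0(t_*+\delta)=d/2$.

To compare $\Xi$ with $\Xi_0$ on this interval, put $\varsigma=\min\{z^2,1\}$. By \eqref{g1}, the times $|t'-\bar t|\leq C\e$
contribute $O(K\e L(\varsigma+L^4\theta))$ to $\Xi-\Xi_0$. During the remaining time, whose length is comparable to $\theta$, layer 1 is on, and
$$-C(\varsigma+L^4\theta)\leq\cG(\sz(t'),t')-\cG(0,t')\leq-c\varsigma+CL^4\theta.$$
As $\e L\ll\theta$, we conclude with \eqref{Y} that on good paths
$$-C(z^2+L^4\theta)d\leq\Xi-\Xi_0\leq CL^4\theta d.$$
Since $K\delta=L^5\theta d$, layer 2 is off for $t\leq t_*+\delta/2$. It is on in $\cT\cap\{t\geq t_*+2\delta\}$, because there
$z^2d\ll K(t-t_*-\delta)$.

Finally, $B_3=B+o(1)$ before $\bar t-\theta$, and $B_3\geq B-\rho^{0.94}$ at all times. So (iii) follows from \eqref{Y}.
\end{proof}

We can now define the data. Put
$$N=\bar B(0,t_*)/\cG(0,t_*)=(1+o(1))b,\qquad K_4=-K-N,\qquad d'=\e^{20}\rho.$$
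Let $F_l(p)\geq0$ be rescaled copies of a fixed bump function, with $\f2\pi\int F_l\,dp=1$. They are supported in
$\rho+[ld,ld+d']$ for $l=1,2,3$, in $\rho+[4d,5d]$ for $l=4$, and in $\rho+[-30d,-29d]$ for $l=0$.
Let $\iota\in C_c^\infty(-6,6)$ be a cut-off equal to $1$ on $[-5,5]$, and
$$\Omega(p,y)=\iota(y/d)\sum_{l=1}^4K_lF_l(p)H_l(y),\qquad\widetilde\Omega=(1+Z_2)\Omega.$$
We have $\|\Omega\|\leq L^C$, and the derivatives of $\Omega$ of any fixed positive order are $O(L^C/\rho)$.
For $n\geq1$ we set, in the original units,
\begin{equation}\label{data}
u^{(n)}(\tin)=u^{(n-1)}(\tin)+\PP\Bigl(0,\,0,\,\sa\,\tau_n^{-\f12}\,\f{x_2}{x_1}\,\Omega(p,y-\ka\rho)\,\psi_0(z)\Bigr).
\end{equation}
In the $n$-th units, the new vorticity has $\zeta=0$ and $x_1\omega^1=\sa\,\widetilde\Omega(p,y-\ka\rho)\psi_0$, and it satisfies
$|h|\leq e^{(2\ka+o(1))\rho}$. For $n=0$ we set
\begin{equation}\label{data0}
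u^{(0)}(\tin)=\PP(x_2\Omega^0,0,0),\quad
\Omega^0=\Omega(p,y+Y(\tin))G(z,\tin)+\iota(y/d)F_0(p)\bar B(z,\tin),
\end{equation}
so that $\zeta=(1+Z_2)\Omega^0$ and $h=(0,\p_z\Omega^0)$. In both cases the field is extended symmetrically before $\PP$ is applied.

\section{Reduction to a scalar equation}\label{Sect5}

Let $u=u^{(n)}$. We use a continuity argument on the interval ending at $t_*+3D$. Its assumptions are \eqref{A} with $C_*=2$, and
\begin{equation}\label{boot}
\exp\Bigl(2\int|ZV|\,dt\Bigr)\leq E\quad\text{along every piece of trajectory in }\cB_n.
\end{equation}
They keep the vorticity bounded, so the solution exists as long as they hold. At $\tin$ the conclusions of
Proposition \ref{energy} are clear, and the argument below shows that the assumptions hold initially.

We call a quantity {\it tiny} if it is $O(e^{-c\rho})$. Factors $e^{o(\rho)}$, including changes of units, do not affect this notion.
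By Proposition \ref{energy}, Lemma \ref{lemell} and Sobolev's inequality, the vorticity and each part of the velocity
considered below have $C^k$ norm at most $e^{C\rho}$ on the boxes, in the variables $(p,y,z)$. Here $C$ is independent of $k$. By
interpolation, a bound $e^{a\rho}$ on such a function passes to its derivatives of order at most $10$, with a loss $e^{C\rho/k}$.
We fix $k$ so large in terms of $\ka$ that these losses are harmless. In particular, derivatives of tiny quantities are tiny.
\smallskip

{\bf Step 1. The velocity of the new generation.} On its support, \eqref{supp} gives
$x_1^2\leq e^{-(2\ka+o(1))\rho}$ and $x_2^2\leq e^{-(4\ka+o(1))\rho}$. Apply the maximum principle to the system
\eqref{vort} for $(h,e^{\ka\rho}\zeta)$. Its coefficients have time integral $o(\rho)$, so
\begin{equation}\label{hbound}
|h|\leq e^{(2\ka+o(1))\rho}\quad\text{on }\cB_n.
\end{equation}
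From now on $\zeta$ and $h$ denote the parts supported in $\cB_n$. Let $v$ be the velocity which they induce, and $U=U[\zeta]$, computed for each $z$. Then
$$v^\h=(x_1U_1,x_2U_2)-\nabla_\h\Delta_\h^{-1}\p_zv^3.$$
The horizontal section of $\cB_n$ has area $e^{-(2+o(1))\rho}$. Integrating the Biot-Savart kernel first in $z$, we get
$$\|\p_z^lv^3\|\lesssim e^{-(1+o(1))\rho}\|\p_z^l\omega^\h\|_{L^\infty(\cB_n)}\leq e^{-\rho/2}\qquad(l\leq4).$$
A planar multiplier of degree zero maps $f$ to a function bounded by
$C(i\|f\|+2^{-i}\|f\|_{H^2(\R^2)})$, for any integer $i\geq1$. Taking $i\sim C\rho$ shows that
$\nabla_\h^2\Delta_\h^{-1}\p_z^lv^3$ is tiny on $\R^3$. By \eqref{BS5}, $U$ is tiny on the old boxes and on
$\cB_n\cap\{y\geq\ka\rho/2\}$.

{\bf Step 2. The old generations.} Proposition \ref{energy}(ii) now applies. By interpolation, all quantities in \eqref{A}
change by tiny amounts on the old boxes. This proves (A)$_n$ for $j<n$. Moreover $u-v-u^{(n-1)}$ is tiny in $C^5(\R^3)$.
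The $C^5(\R^3)$ norm of $u^{(n-1)}$ is $e^{o(\rho)}$, and $r$ is tiny on $\cB_n$. Taylor's formula therefore gives, up to tiny errors,
\begin{equation}\label{Vw}
V=\bar V+U,\quad w=\sw\quad\text{on }\cB_n,\qquad a_n=\cA[\zeta](0),\qquad\sw_n=\sw,
\end{equation}
where $\bar V=(-A,A-\p_z\sw)$.

{\bf Step 3. The horizontal vorticity.} Let $q=x_1^2h_1$. For $n\geq1$, let $\bar q$ have the same initial value and solve
$$(\p_t+\bar V\cdot Z+\sw\p_z-\p_z^2)\bar q=-2A\bar q.$$
For $n=0$ let $\bar q=0$. The function $\bar q$ is also supported in \eqref{supp}. Since $\bar h=\bar q/x_1^2$ solves the same equation with
zero right-hand side, $\bar h$ and its first derivatives satisfy \eqref{hbound}.

We claim that $q-\bar q$ is tiny. If $y\leq(1-\f54\ka)\rho$, both terms are tiny. A backward trajectory starting from a
larger $y$ stays in $\{y\geq\ka\rho/2\}$ as long as it is in the box, by (C)$_n$. In this region $V-\bar V$ and $ZV$ are tiny, so
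$$\cL(h_1-\bar h)=h\cdot ZV_1-\tau_n^{-1}\zeta\p_zV_1-(V-\bar V)\cdot Z\bar h-(w-\sw)\p_z\bar h=O(e^{(2\ka-c)\rho}).$$
Since $h_1-\bar h$ vanishes initially and near $\p\cB_n$, the claim follows after multiplication by $x_1^2$.

By \eqref{hbound}, $\eta_2$ is tiny, and so is $\Gamma\eta$ for $y\leq500d$. For larger $y$ we have $\eta_1=q$.
Also $q\,\p_zU_1$ is tiny, since at each point one of its factors is. Hence \eqref{vort} becomes
\begin{equation}\label{scalar}
(\p_t+V\cdot Z+\sw\p_z-\p_z^2-\p_z\sw)\zeta=\bar q\,\p_zA+\text{tiny},
\end{equation}
and the remainder is tiny together with two $Z$-derivatives.

Let $n\geq1$. The Feynman-Kac formula expresses $\bar q$ as $\sa\psi$ times an average of translates
$\widetilde\Omega(p+O(1),y-\ka\rho-\Sigma+O(1))$. Here $\Sigma=-\int A$ along the path, and the paths are weighted by $e^{2\Sigma}$.
In particular $|Z^l\bar q|\leq\sa|\psi|\,\|Z^l\widetilde\Omega\|$, and $\sa\Psi\leq L^C$. We always have $\Sigma\leq\Phi+1$. By
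Lemma \ref{lemturn}, the paths with $\Sigma\leq\Phi-\rho^{0.98}$ have weight at most $e^{-\rho^{0.98}}\Psi$.
Since $\ka\rho+\Phi=b$, we obtain
\begin{equation}\label{source}
{\bf1}_\cW\,\bar q\,\p_zA=S(z,t)\Bigl(\Omega\bigl(p,y-b+O(\rho^{0.99})\bigr)+O(L^C/\rho)\Bigr)+O(\rho^{-20}).
\end{equation}
This part of the source and its $Z$-derivatives are $O(\rho^{-20})$ unless $|y-b|\leq7d$.
By Lemma \ref{lemturn} and \eqref{past}, the source outside $\cW$ and its $Z$-derivatives are $O(\rho^{-18})$ in $L^1_t(L^\infty)$.
Before the time $t_{n-1}$ we have $|\psi|\leq e^{o(\rho)}$, so that $\bar q$, $\eta$ and $\zeta$ are tiny. The remaining time interval has length at most $L^C$.

{\bf Step 4. Estimates for $\zeta$.} On this remaining interval put
$$\varpi(t)=1+\int_{t'<t}(t-t')^{-\f12}\|S(t')\|_{L^1_z}\,dt'.$$
Then $\int\varpi\,dt\leq L^C$, and $\varpi\leq C$ for $t\geq\f14$. For $n\geq1$ we have $|S|\leq L^C\ell^{-3}$, hence $\varpi\leq L^C\rho^{1/4}$.
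The Feynman-Kac formula for \eqref{scalar} and for its $Z$-derivative, together with \eqref{boot}, gives
\begin{equation}\label{zeta}
\|\zeta\|\leq L^C\varpi,\qquad\|Z\zeta\|\leq E^2\varpi/\rho.
\end{equation}
Differentiate \eqref{scalar} twice. By \eqref{BS3} and \eqref{BS4}, the growth rate of $\|Z^2\zeta\|$ is
$O(1+\|\zeta\|+\rho\|Z\zeta\|)$. Thus $\|Z^2\zeta\|\leq\exp(E^3)$. Inserting this in Lemma \ref{lemBS} and using \eqref{Vw}, we find on $\cB_n$
\begin{gather}
\dot p=O(E^3\varpi),\qquad\dot y=-A-\f2\pi\int_{-\infty}^m\zeta_*\,dp+O(E^3\varpi),\label{flow}\\
|ZV|\lesssim|\zeta_*(m)|+E^6\varpi/\rho.\label{Lip}
\end{gather}
So the depth changes by at most $E^4$ along a trajectory. For $t\geq-1$ we may treat the terms with $\sw$ in \eqref{scalar} as errors.
Then \eqref{source} gives, for $t\geq\f34$,
\begin{equation}\label{rep}
\zeta(p,y,z,t)=\int\Omega\bigl(p,\,y(t^\circ)-b+O(\rho^{0.99})\bigr)\,d\mu_{z,t}+O(E^5/\rho),
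\end{equation}
where $y(\cdot)$ is the backward trajectory from $(p,y)$ along the path $\sz$.
For $n=0$, \eqref{rep} holds at the depths of layers 1--4 directly from \eqref{data0}, if trajectories are continued
for $t<\tin$ by $\dot y=-B$.

The vorticity of these layers is $O(\rho^{-16})$ for $|z|\geq L/8$. Moreover
\begin{equation}\label{early}
|\zeta|+|Z\zeta|\leq\rho^{-16}\qquad\text{for }t\leq\tfrac34,\ y\leq\rho/10.
\end{equation}
Indeed, $B\leq b+d$, so a backward trajectory from such a point has $y<b-7d$ at the times of $\cW$.

{\bf Step 5. Verification of {\rm(A)$_n$} on the new box.} By \eqref{zeta}, $|\zeta|\leq\rho^{0.26}$ and $|V|\leq\rho^{1.27}$.
By Step 3, $|\Gamma\eta|+|Z\eta|\leq L^C$. Equations \eqref{scalar} and \eqref{weighted} then give
$|(\p_t-\p_z^2)\zeta|\leq\rho^{0.76}$ and $|(\p_t-\p_z^2)\eta|\leq\rho^{1.28}$. By Lemma \ref{lemheat},
$$|\p_z\zeta|\leq\rho^{0.52},\qquad|\p_z\eta|\leq\rho^{0.65}.$$
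In $\{y\leq\rho/10\}$, \eqref{zeta} and \eqref{early} show that $|\zeta|+|(\p_t-\p_z^2)\zeta|\leq R^{1/2}$ at all times.
So $\zeta$ is $O(R^{1/2})$ there in $C^{1,1/2}_z$ and in $C^{1/2}_t$. The rest of the box makes a tiny contribution to $\cA$.
Hence $|\cA[\p_z\zeta]|\leq\rho R$, and \eqref{BS1} gives
$$|\p_zU|\leq\rho^{1.53},\qquad x_i^2\phi_i^{-1}|\p_zU_i|\lesssim\rho R,$$
because $x_1^2/\phi_1\leq e^{-2y_-}$ and $x_2^2/\phi_2\leq e^{-2y_+}$. Finally, for $|y|\geq300d$ the integral in
\eqref{flow} vanishes. Together with \eqref{past} and \eqref{Vw}, these bounds prove \eqref{A} on $\cB_n$ with $C_*=1$.
There is room for the factor $L^C$ which relates the units $n-1$ and $n$, and before $t_{n-1}$ the new generation is tiny.
We have also obtained the two H\"older bounds in (B)$_n$, its assertions for $t\leq0$, and its assertion on $\sw_n$.

\section{The dynamics of the layers}\label{Sect6}

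\subsection{The vorticity on the diagonal}
By \eqref{rep}, at the depths of layer $l$ we have
\begin{equation}\label{sign}
\zeta_*=K_lF_l(p)\,G_l(p,z,t)+O(E^5/\rho),\qquad-C\rho^{-\f1{15}}\leq G_l\leq\cG+C\rho^{-\f1{15}}.
\end{equation}
Here $G_l$ is the $\mu_{z,t}$-integral of $\iota(\cdot/d)H_l$, evaluated at the {\it label} $y(t^\circ)-b+O(\rho^{0.99})$.

When $n=0$ we must also consider layer 0. By \eqref{flow}, its trajectories are almost at rest for $|y|\geq2d$.
So those which end in $|y|\leq d$ start where $\iota=1$. Since $\bar B$ solves the heat equation, this layer equals
$(F_0+O(E^5/\rho^2))\bar B$ for $|y|\leq d$, up to a tiny error. Its contribution to $A_0$ is therefore
$(1+O(E^6/\rho))\bar B$, up to a tiny error. In \eqref{flow} it contributes $B$ at all $m\geq\rho-20d$, up to $O(E^6)$.
Thus layers 1--4 feel the outer strain $B$ for every $n\geq0$.

By \eqref{flow} and \eqref{sign}, for $t\geq\f34$ and $\rho-20d\leq m\leq\rho+3.9d$,
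\begin{equation}\label{inward}
\dot y\leq-b/2\quad\text{if }|\sz|\leq L,\qquad\dot y\leq E^7\quad\text{always}.
\end{equation}
For $m<\rho+d$ only $B$ acts. So the labels of good paths ending on the diagonal never exceed $5d$,
and the cut-off $\iota$ plays no role.
\smallskip

{\bf Step 1. Nothing arrives before $1-\theta$.} Let $n\geq1$. As long as $|\zeta_*|\leq\rho^{-1/2}$, \eqref{flow} and \eqref{Y}
show that the labels are at most $Y(t)+3\e\rho$, which is negative for $t\leq1-\theta$. All $H_l$ vanish there, so
$\zeta_*=O(E^5/\rho)$. By \eqref{early} and continuity, this holds up to $t=1-\theta$.

{\bf Step 2. The thin layers.} We claim that for $l=1,2,3$ and $t\geq1-\theta$,
\begin{equation}\label{thin}
G_l=g_l+O(\e^{20-3l}),
\end{equation}
and that the error is $O(e^{-cL^2})$ wherever the layer is on or off.

We argue by induction on $l$. Follow a good path backward from a point of the diagonal in layer $l$. By \eqref{inward}, $y$
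increases and reaches $2d'$ within a time $Cd'/\rho$. Since $|B_l|\leq\e^{-2}\rho$, the true and the model displacements
differ by $O(\e^{18}\rho)$ during this time. While $2d'\leq y\leq0.9d$, the integral in \eqref{flow} covers exactly the
layers preceding $l$. By the induction hypothesis, the speed then differs from $B_l$ by $O(\e^{21-3l}\rho)$.
Before the time $1-\theta$, both speeds equal $B$ up to an error whose integral is $O(E^7)$, by Step 1.
Therefore the label and the argument of $H_l$ in \eqref{model} either differ by $O(\e^{21-3l}\rho)$, or both exceed $0.8d$, where $H_l$ is constant.
Since $|H_l'|\lesssim(\e\rho)^{-1}$, the claim follows.

{\bf Step 3. The thick layer.} We claim that
\begin{equation}\label{thick}
G_4=\cG+O(e^{-cL^2})\qquad\text{for }t\geq1+10\theta,\ |z|\leq\tfrac1{10}.
\end{equation}
Take a good path ending on the diagonal in layer 4. By \eqref{inward}, its trajectory has never been in
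$\{y<0,\ m\leq\rho+3.5d\}$, since it could not have returned from there. During $[1+\theta,1+9\theta]$ layer 3 is on. So
wherever $m\geq\rho+3.1d$ we have
$$-\dot y\geq(3K-K-N)\cG-o(K)\geq\tfrac32K.$$
This region has width at most $4d$ in $y$, whereas $\f32K\cdot8\theta=12d$. Going backward, the trajectory therefore leaves
it on the side $y>0$. By \eqref{inward} it does not come back. Thus its label exceeds $0.8d$, where $H_4=1$.
This proves \eqref{thick}, and we say that layer 4 is on at these points.

{\bf Step 4. End of the continuity argument.} We estimate $\int|\zeta_*(m)|\,dt$ along an arbitrary trajectory.
The error terms and layer 0 contribute $O(1)$. Layer 4 has size $O(1/\theta)$ and is present for a time at most $2Q^2\theta$,
so it contributes $O(Q^2)$.

For $l\leq3$ only the times with $|\sz|\leq L/8$ matter. At these times \eqref{thin} gives, at the depths of layer $l$,
$$-\dot y\geq b/2+K_l(g_l)_+\cF_l(m),\qquad\cF_l(m)=\f2\pi\int_{-\infty}^mF_l\,dp.$$
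By \eqref{inward}, $y-E^7t$ is decreasing in this zone, and $p$ is constant up to $E^4$. Such shifts are negligible
compared with $d'$. So each of the two sets $\{\pm y>0,\ m\in{\rm Supp}\,F_l\}$ is crossed at most once.
Using $m$ as the variable of integration, and $g_l\leq2$, we bound the contribution of layer $l$ by
$$C+C\int\f{2K_lF_l(m)}{b/2+2K_l\cF_l(m)}\,dm\lesssim\log\f1\e\lesssim Q.$$
By \eqref{Lip}, the left-hand side of \eqref{boot} is at most $e^{CQ^2}\ll E$. All the assumptions of the continuity
argument have now been improved. Hence $u^{(n)}$ exists and satisfies the estimates above up to $t_*+3D$.

\subsection{Proof of Proposition \ref{main}}
By \eqref{Vw}, \eqref{BS6} and \eqref{sign}, for $t\geq1-\theta$,
\begin{equation}\label{An}
A_n=B+\sum_{l=1}^4K_l\bar G_l+O(E^6),\qquad\bar G_l=\f2\pi\int F_lG_l\,dp.
\end{equation}
Before that time $|a_n|\lesssim E^6$. For $|z|\geq L/8$, layers 1--4 contribute only $O(\rho^{-15})$.
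This gives $|a_n|\leq1$ for $|z|\geq R$, also when $n=0$, because $\bar B$ is Gaussian.

{\bf Step 1. The new parameters.} Let $t_{n+1}$ be the time $t_*$. On $[1+11\theta,\bar t-\theta]$ the first three layers are off and
layer 4 is on near $z=0$. So $\sup_z(-A_n)=(1+o(1))K$ and $A_n\leq B+\rho^{0.94}$ there. The rest of $[1-\theta,t_*]$ has length
$O(\theta)$, and on it $|a_n|\lesssim K$. Since $KQ^2\theta=Q\rho$, $K\theta=d$ and $\int\|A\|dt\leq4\rho$, we get
$$\int_{t<t_*}\sup_z(-A_n)\,dt=(1+o(1))Q\rho,\qquad\int_{t<t_*}\sup_zA_n\,dt\leq5\rho.$$
We define $\rho_{n+1}$ by setting the first integral equal to $(1-2\ka)\rho_{n+1}$. The second is then at most $6d_{n+1}$.

For $t\geq t_*$ we have $|A_n|\leq(1+O(1/L))K_2$. In $\cT\cap\{t\geq t_*+2\delta\}$, layers 1, 2, 4 are on and layer 3 is off. Thus in this region
\begin{equation}\label{newB}
|A_n-\bar B'|\leq2R,\qquad\bar B'\eqdef\bar B+(K_2-N)\cG=(1+O(1/L))K_2.
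\end{equation}
We define $D'=\tau_{n+1}/\tau_n$ by $\int_{t_*}^{t_*+D'}A_n(0,t)\,dt=(1-\ka)\rho_{n+1}$.
Then $D'=(\f{1-\ka}{1-2\ka}+o(1))D$, and $T_{n+1}$ occurs before $t_*+3D$. This proves \eqref{growth}. Also
$\int\|a_n\|dt\leq3\rho_{n+1}$ up to $T_{n+1}$, which completes (B)$_n$.

{\bf Step 2. Proof of {\rm(D)$_{n+1}$}.} In the new units, strains are multiplied by $D'$, and $\p_t$, $\p_z^2$ gain a further
factor $D'\leq2\e/L^3$. So \eqref{newB} gives \eqref{Bbar}, and the upper bound on $A_n$ gives the required upper bound on the strain.
The region in \eqref{tube} is contained in $\cT$. By Lemma \ref{lemmodel}(ii), \eqref{thin} and \eqref{newB}, the integral in \eqref{tube} is at most
$$CK_2\Bigl(\delta\cdot\f{L^3\delta}\e+D\cdot L^2D\Bigr)=CQ\rho\,\e\,(L^{-6}+L^{-1})\leq\e_{n+1}\rho_{n+1}.$$

{\bf Step 3. Proof of {\rm(C)$_{n+1}$}.} Put $\beta=\bar B-N\cG$, so that $\beta(0,t_*)=0$.
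For $|z|\leq\f1{10}$ and $|t-t_*|\leq\delta/2$, layers 1 and 4 are on while layers 2 and 3 are off. So $|A_n-\beta|\leq2R$ there.
Interpolating with the bound $C\rho R$ in $C^{1,1/2}$ gives $|\p_z(A_n-\beta)|\lesssim\rho^{2/3}R$.
On the new set $\cN$, both $\p_t\beta$ and $\p_z^2\beta$ equal $(\f12+o(1))N$. After the change of units, these are the required
estimates on $\cN$, with $\gamma=\f25N(D')^2$.

It remains to check the sign outside $\cN$. For $t\geq t_*-\delta$ and $|z|\leq L/8$, layer 1 is on. So \eqref{sign} gives
$A_n\geq\beta-\rho^{0.94}$, and we have
$$\beta(z,t)\geq\tfrac N5\min\{z^2,1\}+\tfrac N3(t-t_*)_+-N(t-t_*)_-.$$
At the points outside $\cN$ which occur in (C)$_{n+1}$, the right-hand side is at least $\rho R^{-3}$. Hence $A_n\geq0$ there.
For $|z|\geq L/8$ we have $A_n\geq-2\rho^{-4}$, by (C)$_n$, or by $\bar B>0$ if $n=0$. In the new units this becomes
$A_n\geq-4D\rho^{-4}\geq-\rho_{n+1}^{-4}$.

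This closes the induction. By Step 2 of Section \ref{Sect5}, $\zeta^{(n)}-\zeta^{(n-1)}=O(e^{-c\rho_n})$ on $\cB_j$ for $n>j$,
which gives the uniform convergence. Finally, \eqref{thick} shows that
$$\int_{t_j}^{t_{j+1}}\|\zeta^{(j)}\|_{L^\infty(\cB_j)}\,dt\gtrsim\f{K}{d}\,Q^2\theta\,\Big|_{\rho=\rho_j}=Q_j^2,$$
so the limit has norm at least $1$. This completes the proof of Proposition \ref{main}.

\section{Blow-up with small initial data}\label{Sect7}

\subsection{The proof of Theorem \ref{thm1}}
{\bf Step 1. The limiting datum.} The field to which $\PP$ is applied in \eqref{data} has size
$e^{-(2-2\ka+o(1))\rho_n}$. Its support has volume $e^{-(2+o(1))\rho_n}$, and each derivative costs at most
$e^{(1+\ka+o(1))\rho_n}$. The projector $\PP$ is bounded on $H^s\cap C^{1,s-2}$. Therefore, for $n\geq1$,
\begin{equation}\label{incr}
\|u^{(n)}(\tin)-u^{(n-1)}(\tin)\|_{H^s\cap C^{1,s-2}}\leq e^{(s(1+\ka)-3+2\ka+o(1))\rho_n}\leq e^{-c\rho_n}.
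\end{equation}
So $u^{(n)}(\tin)$ converges in $H^s\cap C^{1,s-2}$ to a divergence-free field $u_{\rm in}$.
All the $u^{(n)}$ are smooth on $[\tin,t_\infty]$, where $t_\infty=\lim t_n\leq T_0<\infty$.

{\bf Step 2. Finite lifespan.} Suppose that $u$ is a solution on $[\tin,t_\infty]$ with datum $u_{\rm in}$, in the class
\eqref{class} for some $\sigma>2$. The one-dimensional interpolation inequality in $x_3$ and the planar Sobolev embedding give
$$u,\ \nabla_\h u\in L^4([\tin,t_\infty];L^\infty).$$
We use the energy estimate from the uniqueness proof in \cite{HL}. For $\tilde u=u^{(n)}-u$, integrating by parts in the term containing $\p_3u$ gives
$$\f12\f d{dt}\|\tilde u\|_{L^2}^2+\|\p_3\tilde u\|_{L^2}^2\leq
\|\nabla_\h u\|\,\|\tilde u\|_{L^2}^2+2\|u\|\,\|\tilde u\|_{L^2}\|\p_3\tilde u\|_{L^2}.$$
By Gronwall's inequality, $u^{(n)}\to u$ in $L^\infty_t(L^2)$. Thus on each box the limit of $\zeta^{(n)}$ is $-\omega^3$.
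Proposition \ref{main} now gives
$$\int_{t_j}^{t_{j+1}}\|\omega^3\|\,dt\geq1\qquad\text{for every }j\geq1.$$
This contradicts $\nabla_\h u\in L^1([\tin,t_\infty];L^\infty)$.

{\bf Step 3. Smallness.} With $\lambda=e^{\rho_0}$, the map
$$u\longmapsto\nu_3\lambda^{-1}u\bigl(\tin+\nu_3\lambda^{-2}t,\ x/\lambda\bigr)$$
sends solutions with unit viscosity to solutions of \eqref{NS}, and it preserves the class \eqref{class}.
Let $u_0=\nu_3\lambda^{-1}u_{\rm in}(\cdot/\lambda)$ and $T=\lambda^2(t_\infty-\tin)/\nu_3$.

After this dilation, the field to which $\PP$ is applied in \eqref{data0} is bounded by $\nu_3\lambda^{-2+o(1)}$, together with three
derivatives. Its horizontal support has area $\lambda^{o(1)}$, and it is Gaussian in $x_3$ with width $\lambda^{1+o(1)}$.
The norms of the increments \eqref{incr} are multiplied by at most $\nu_3\lambda^{1/2}$. Hence
\begin{equation}\label{small}
\|u_0\|_{H^s}+\|u_0\|_{C^{1,s-2}}\leq\nu_3\Bigl(\lambda^{-\f32+o(1)}+\lambda^{\f12}\sum_{n\geq1}e^{-c\rho_n}\Bigr).
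\end{equation}
Since $\rho_1\geq Q_0\rho_0$, the right-hand side is at most $\varepsilon_0$ when $\rho_0$ is large. This proves Theorem \ref{thm1}.

\subsection{The proof of Corollary \ref{col1}}
Apply the same rescaling to the solutions $u^{(n)}$. Their initial data satisfy \eqref{small}.
The quantity $\int\|\omega^3\|\,dt$ is invariant under the rescaling, and it tends to infinity with $n$ by Proposition \ref{main}.

\begin{thebibliography}{99}

\bibitem{ABC} L. Alp\"oge, T. Buckmaster and M. P. Coiculescu, Finite-time singularity formation for the
three-dimensional Euler equations, arXiv:2611.26772.

\bibitem{CDGG} J.-Y. Chemin, B. Desjardins, I. Gallagher and E. Grenier, Fluids with anisotropic viscosity,
{\it M2AN Math. Model. Numer. Anal.}, {\bf 34} (2000), 315--335.

\bibitem{CLM} D. C\'ordoba, A. La\'\i n-Sanclemente and L. Mart\'\i nez-Zoroa, Finite-time singularity via multi-layer
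degenerate pendula for the 2D Boussinesq equation with uniform $C^{1,\sqrt{4/3}-1-\epsilon}\cap L^2$ force, preprint (2025);
see also A. La\'\i n-Sanclemente, Notes for a seminar on vortex layer cascades, arXiv:2611.32419.

\bibitem{CMZ1} D. C\'ordoba, L. Mart\'\i nez-Zoroa and F. Zheng, Finite time singularities to the 3D incompressible
Euler equations for solutions in $C^\infty(\R^3\setminus\{0\})\cap C^{1,\alpha}\cap L^2$, {\it Ann. PDE}, {\bf 11} (2025), article 19.

\bibitem{CMZ2} D. C\'ordoba, L. Mart\'\i nez-Zoroa and F. Zheng, Finite time blow-up for the hypodissipative
Navier Stokes equations with a force in $L^1_tC^{1,\epsilon}_x\cap L^\infty_tL^2_x$, arXiv:2407.06776.

\bibitem{El} T. M. Elgindi, Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible
Euler equations on $\R^3$, {\it Ann. of Math.}, {\bf 194} (2021), 647--727.

\bibitem{FK} H. Fujita and T. Kato, On the Navier-Stokes initial value problem I,
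{\it Arch. Ration. Mech. Anal.}, {\bf 16} (1964), 269--315.

\bibitem{HL} T. Hao and Y. Liu, The influence of viscous coefficients on the lifespan of 3-D anisotropic
Navier-Stokes system, arXiv preprint (2021).

\bibitem{KS} A. Kiselev and V. \v Sver\'ak, Small scale creation for solutions of the incompressible
two-dimensional Euler equation, {\it Ann. of Math.}, {\bf 180} (2014), 1205--1220.

\bibitem{KT} A. Kiselev and C. Tan, Finite time blow up in the hyperbolic Boussinesq system, arXiv:1609.02468.

\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva,
{\it Linear and Quasi-linear Equations of Parabolic Type}, Amer. Math. Soc., 1968.

\bibitem{LWZ} H. Lin, J. Wu and Y. Zhu, Global solutions to 3D incompressible MHD system with dissipation
in only one direction, arXiv:2210.16434.

\bibitem{MR} N. Masmoudi and F. Rousset, Uniform regularity for the Navier-Stokes equation with Navier
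boundary condition, {\it Arch. Ration. Mech. Anal.}, {\bf 203} (2012), 529--575.

\bibitem{OE} OpenAI, Finite time blowup for the Euler equation, manuscript (2026); exposition by F. Zheng, arXiv:2610.02509.

\bibitem{ONS} OpenAI, Finite time blowup for Navier-Stokes, manuscript (2026); see also Z. Lei and X. Ren, arXiv:2611.41379.

\bibitem{Pa} M. Paicu, \'Equation anisotrope de Navier-Stokes dans des espaces critiques,
{\it Rev. Mat. Iberoam.}, {\bf 21} (2005), 179--235.

\bibitem{PZ} M. Paicu and P. Zhang, Global strong solutions to 3-D Navier-Stokes system with strong
dissipation in one direction, arXiv:1812.06260.

\bibitem{PZhu} M. Paicu and N. Zhu, Stability for the Navier-Stokes and incompressible porous media
equations with only vertical dissipation on $\R^2$, arXiv:2611.23937.

\bibitem{Zl} A. Zlato\v s, Exponential growth of the vorticity gradient for the Euler equation on the torus, arXiv:1310.6128.

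\end{thebibliography}

\end{document}
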